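# Colorings with Δ+1 Colors on General Graphs: Mean-Square Spatial Mixing and a Unique Periodic Gibbs Measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Proper $q$-colorings of the $\Delta$-regular tree have a unique Gibbs measure exactly when $q\ge\Delta+1$. The same number of colors is conjectured to suffice on every graph of maximum degree $\Delta$. We prove two forms of this conjecture at $q\ge\Delta+1$, with no assumption on short cycles or growth. First, strong spatial mixing holds on every graph when influences are measured in mean square over the vertices; this fails for $q=\Delta$. Second, on every Cayley graph of a sofic group, the uniform colorings of all finite approximations converge to one Gibbs measure, which is a factor of i.i.d. For amenable, free and surface groups, with any generating set, it is the only periodic Gibbs measure. The proofs start from a recent three-color inequality of Mizgerd. The conjecture for arbitrary Gibbs measures remains open.

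## 1 Introduction

Color a graph of maximum degree $\Delta$ uniformly at random with $q$ colors, after fixing the colors of some vertices. How many colors are needed before changes to the fixed colors stop being felt far away? This is the question of *strong spatial mixing* (SSM). Its infinite-volume counterpart asks when the Gibbs measure is unique.

On trees the answer is well understood. Jonasson [14] proved uniqueness for $q\ge\Delta+1$, and Brightwell and Winkler [3] showed that it fails for fewer colors. SSM on trees was proved for $q$ above about $1.763\Delta$ by Ge and Štefankovič [12], above about $1.59\Delta$ by Efthymiou, Galanis, Hayes, Štefankovič and Vigoda [8], and for $q\ge\Delta+3$ by Chen, Liu, Mani and Moitra [5]. D'Ambrosio has announced the case $q\ge\Delta+1$ (see [17]).

The tree is expected to be the worst case: $\Delta+1$ colors should give uniqueness on every graph (see [3, 22]). Much less is known here. Dobrushin's condition needs $q>2\Delta$ [20], and contractive couplings reach $11\Delta/6$ [23] and $1.809\Delta$ [4]. On triangle-free graphs, SSM holds above about $1.763\Delta$ [11, 13].

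The corresponding question for Markov chains was settled recently. Mizgerd [16] proved that the Glauber dynamics mixes rapidly for $q\ge\Delta+2$. Boban et al. [2] proved optimal mixing for $q\ge(1+\varepsilon)\Delta$ and large $\Delta$. On graphs such as $\mathbb Z^d$, mixing in time gives mixing in space [7]. That argument needs spheres to grow slowly, and we obtain conclusions that do not.

**Theorem 1 (informal version of Theorems 2 and 4 and Corollary 5).** *Let $q\ge\Delta+1$.*

1. *On every graph of maximum degree $\Delta$, changing the fixed colors on a set $D$ has total squared influence $O(|D|e^{-\lambda\ell})$ on the vertices at distance at least $\ell$ from $D$.*
2. *Every sofic Cayley graph of degree $\Delta$ carries a Gibbs measure that is a factor of i.i.d. It is the only invariant Gibbs measure that arises as a limit of colorings of finite graphs.*
3. *For amenable groups, free groups and surface groups, it is the only periodic Gibbs measure.*

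The first statement is false for $q=\Delta$. The third is false on the tree for $3\le q<\Delta$ [3]; we do not treat $q=\Delta$ there.

**What is not proved.** These results fall short of the full conjecture. The set $D$ may have size exponential in $\ell$, so part 1 gives worst-case SSM only on graphs of small exponential growth rate. Parts 2 and 3 do not exclude non-periodic Gibbs measures.

**Sources of the ideas.** Our main input is Mizgerd's three-color inequality, and Section 4 adapts his use of it to lists and to $\Delta+1$ colors. Section 5 gives a short proof of an entropy factorization of the kind due to Chen, Liu and Vigoda [6]. Finite approximations were used to study Gibbs measures on groups by Shriver [21]. The main new step, in Section 8, turns entropy decay on finite graphs into a factor of i.i.d. on the infinite graph. It uses Marton's sequential coupling [15] in a random order, as in the percolative entropy of [1]. A different construction, for the Ising model on trees, is due to Nam, Sly and Zhang [18].

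Section 2 gives the formal statements and Section 3 outlines the proof.

## 2 Definitions

Throughout, $q\ge3$, graphs are simple, and colorings are proper. We write $\|\cdot\|$ for total variation distance, $\nu_A$ for the marginal of $\nu$ on $A$, and $B_r(v)$ for the ball of radius $r$ around $v$. When all degrees are below $q$, we have $|B_r(v)|\le q^r$.

Let $\eta$ be a coloring of a vertex set $\Lambda$ in a finite graph. We write $\mu^\eta$ for the uniform distribution on the $q$-colorings that extend $\eta$.

**Theorem 2.** *There are constants $\lambda=\lambda(q)>0$ and $C=C(q,r)$ with the following property. Let $G$ be a finite graph of maximum degree $\Delta\le q-1$. Let $\eta,\eta'$ be colorings of $\Lambda\subseteq V(G)$ that differ on the set $D$. Then for all $\ell\ge0$,*
$$\sum_{v:\ \mathrm{dist}(v,D)\ge\ell}\big\|\mu^{\eta}_{B_r(v)}-\mu^{\eta'}_{B_r(v)}\big\|^2\le C\,|D|\,e^{-\lambda\ell}.$$

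To see that $q=\Delta$ fails, take a long path and attach to each vertex $\Delta-2$ leaves with fixed colors $3,\dots,q$. The color of one endpoint then determines the whole path.

Conditioning on the sphere of radius $\ell$ around $v$ shows that Theorem 2 gives ordinary SSM whenever spheres have size $O(e^{\lambda'\ell})$ with $\lambda'<\lambda$.

Now let $\Gamma$ be an infinite group with a finite symmetric generating set. Let $G$ be its Cayley graph, with edges labelled by generators, root $o$ and degree $\Delta$.

A distribution on colorings of $G$ is a *Gibbs measure* if, for each finite set $A$, the coloring of $A$ given the rest is uniform among the proper extensions. It is *invariant* if $\Gamma$ preserves it, and *periodic* if a subgroup of finite index does. It is a *factor of i.i.d.* if it is the image of i.i.d. vertex labels under a measurable $\Gamma$-equivariant map.

**Definition 3.** A vertex of a finite labelled graph is *$r$-good* if its $r$-ball is isomorphic to $B_r(o)$. We identify the two balls. A *sofic approximation* is a sequence of finite labelled graphs $G_n$ of maximum degree at most $\Delta$ in which, for each $r$, the fraction of $r$-good vertices tends to $1$. The group is *sofic* if such a sequence exists.

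An invariant distribution $\nu$ on colorings of $G$ is *sofic* if there are a sofic approximation $(G_n)$ and colorings $\sigma_n$ of $G_n$ with the following property. For each $r$, the law of $\sigma_n$ on the ball around a uniformly random $r$-good vertex converges to $\nu_{B_r(o)}$.

**Theorem 4.** *Let $\Gamma$ be sofic and $q\ge\Delta+1$. There is an invariant Gibbs measure $\mu_G$ with the following properties.*

*(a) It is a factor of i.i.d.*

*(b) Let $(G_n)$ be any sofic approximation, and let $\mu_n$ be the uniform distribution on colorings of $G_n$. For every $r$, the average of $\|(\mu_n)_{B_r(v)}-(\mu_G)_{B_r(o)}\|$ over the $r$-good vertices $v$ tends to $0$.*

*(c) Every sofic invariant Gibbs measure equals $\mu_G$.*

A group is *strongly treeable* if the orbit relation of each of its free probability-preserving actions is generated by a measurable forest. Examples are amenable groups [19], their finite free products, including free groups [10], and groups with a planar Cayley graph, including surface groups [24].

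**Corollary 5.** *If $\Gamma$ is strongly treeable and $q\ge\Delta+1$, then $G$ has exactly one periodic Gibbs measure.*

The generating set is arbitrary, so $G$ may have exponential growth together with large cliques and many short cycles.

## 3 Proof Approach

We work with lists, so that the class of models is closed under fixing colors. An *instance* is a finite graph $(V,E)$ with lists $L_v\subseteq[q]$ satisfying $|L_v|\ge\deg(v)+1$. Let $\mu$ be the uniform distribution on its list colorings. We use three elementary facts.

- Every partial list coloring extends to a full one, greedily.
- Conditioning on a partial coloring gives the uniform distribution of another instance.
- For $c\in L_v$ we have $\mu(\sigma_v=c)\ge q^{-q}$. Indeed, any coloring outside $B_1(v)$ has at most $q^q$ extensions, and at least one of them gives $v$ the color $c$.

Fix the constants
$$\delta=\frac1{8q},\qquad K=q^{2q+1},\qquad \gamma=\delta^{K+1}.$$
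We have not tried to optimize them.

One step of the *block dynamics* $P$ chooses a set $S$ containing each vertex independently with probability $\delta$. It then recolors $S$ uniformly, given the other colors. The components of $S$ are recolored independently. Let $C_v$ be the component containing $v$, with $C_v=\emptyset$ if $v\notin S$. Counting paths gives
$$\mathbb E|C_v|\le\sum_{j\ge0}q^j\delta^{j+1}\le1. \tag{1}$$

Call a family of vertex sets *$M$-bounded* if each set has at most $M$ vertices and each vertex lies in at most $M$ sets. Both main theorems rest on the following estimate.

**Theorem 6.** *For every instance, every distribution $\nu$ on its colorings and every $t\ge0$,*
$$\mathrm{KL}(\nu P^t\,\|\,\mu)\le(1-\gamma)^t\,\mathrm{KL}(\nu\,\|\,\mu).$$
*Moreover, for every $M$-bounded family $(A_i)$,*
$$\sum_i\big\|(\nu P^t)_{A_i}-\mu_{A_i}\big\|^2\le 4M^2\gamma^{-2}(1-\gamma)^t\,\mathrm{KL}(\nu\,\|\,\mu).$$

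The relative entropy is always at most $|V|\log q$. So from any start, a number of steps independent of $|V|$ makes almost all local marginals almost correct.

### 3.1 The three main lemmas

The first lemma is where the threshold $\Delta+1$ enters. We write $\mathrm{osc}\,\varphi=\max\varphi-\min\varphi$.

**Lemma 7.** *For every instance and all functions $\varphi_v:L_v\to\mathbb R$,*
$$\mathrm{Var}_\mu\Big(\sum_v\varphi_v(\sigma_v)\Big)\le\frac q2\sum_v(\mathrm{osc}\,\varphi_v)^2 .$$

The second says that one step of the dynamics removes a fixed fraction of the relative entropy.

**Lemma 8.** *For every instance and every $\nu$, we have $\mathrm{KL}(\nu P\|\mu)\le(1-\gamma)\,\mathrm{KL}(\nu\|\mu)$.*

The third converts relative entropy into a bound on local marginals.

**Lemma 9.** *For every instance, every $\nu$ and every $M$-bounded family $(A_i)$,*
$$\sum_i\|\nu_{A_i}-\mu_{A_i}\|^2\le4M^2\gamma^{-2}\,\mathrm{KL}(\nu\|\mu).$$

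*Proof of Theorem 6.* Iterate Lemma 8, then apply Lemma 9 to $\nu P^t$. ∎

## 4 Flipping two-colored trees: proof of Lemma 7

Let $\alpha$ be a pair of colors. An *$\alpha$-component* of $\sigma$ is a component of the subgraph induced by $\sigma^{-1}(\alpha)$. It is *free* if $\alpha\subseteq L_v$ for each of its vertices $v$. Exchanging the two colors on a free component $T$ is a *flip*, written $F_T$. Flips preserve $\mu$ and do not change the $\alpha$-components.

Order the subsets of $V$ by size, breaking ties in a fixed way. If $T$ is a free $\alpha$-component of $\sigma$ that is a tree, set
$$(D_{\alpha,T}f)(\sigma)=\Big(\frac{I-F_T}{2}\prod_{T'}\frac{I+F_{T'}}2\,f\Big)(\sigma),$$
where $T'$ runs over the free $\alpha$-trees of $\sigma$ that precede $T$. Otherwise set $(D_{\alpha,T}f)(\sigma)=0$. For fixed $\alpha$, these operators are mutually orthogonal projections in $L^2(\mu)$. Put
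$$\mathcal L_\alpha=\sum_T\frac{D_{\alpha,T}}{|T|},\qquad \mathcal L=\sum_\alpha\mathcal L_\alpha .$$

**Theorem 10 (Mizgerd [16, Lemma 2.2]).** *Let $H$ be a finite $3$-colorable graph with an arbitrary set of marked vertices, and give its $3$-colorings the uniform distribution. Define the operators above, with "free" meaning "containing no marked vertex". Then for every $f$,*
$$\|\mathcal Lf\|_2^2\ge\mathbb E\sum_{\alpha,T}\frac{|T|+2-|\partial_HT|}{2|T|^2}\,(D_{\alpha,T}f)^2,$$
*where $\partial_HT$ is the set of edges of $H$ leaving $T$.*

In [16] this is stated with Fourier coefficients in the signs of the components. The operator $D_{\alpha,T}$ is the projection onto the characters whose first unmarked tree is $T$.

*Proof of Lemma 7.* **Step 1: $\mathcal L^2\succeq\frac12\mathcal L$.** If $\alpha$ and $\beta$ are disjoint, then $\mathcal L_\alpha$ and $\mathcal L_\beta$ commute, so their product is positive semidefinite. For a triple of colors $\Theta$, let $\mathcal L_\Theta=\sum_{\alpha\subset\Theta}\mathcal L_\alpha$. Each pair lies in $q-2$ triples, and two distinct overlapping pairs lie together in exactly one. Hence
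$$\|\mathcal Lf\|_2^2\ge\sum_\Theta\|\mathcal L_\Theta f\|_2^2-(q-3)\sum_\alpha\|\mathcal L_\alpha f\|_2^2. \tag{2}$$

Fix $\Theta$, and condition on the set $\sigma^{-1}(\Theta)$ and on the colors outside it. Build a graph $H$ from the subgraph induced by $\sigma^{-1}(\Theta)$ as follows. Add a marked triangle $\{t_c:c\in\Theta\}$, and join $v$ to $t_c$ whenever $c\notin L_v$.

Given a $3$-coloring of $H$, rename its colors so that each $t_c$ has color $c$. This is a six-to-one map onto the support of the conditional distribution. It identifies unmarked components with free components and commutes with their flips. So Theorem 10 applies to $\mathcal L_\Theta$.

For $\Theta=\alpha\cup\{c\}$, the number $|\partial_HT|$ equals
$$\partial_cT:=\#\{\text{edges from }T\text{ to vertices of color }c\}+\#\{v\in T:c\notin L_v\}.$$
Since $T$ is a tree and a free $\alpha$-component,
$$\sum_{c\notin\alpha}\partial_cT=\sum_{v\in T}\deg(v)-2(|T|-1)+\sum_{v\in T}(q-|L_v|).$$

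Now substitute Theorem 10 into (2). The coefficient of $(D_{\alpha,T}f)^2/(2|T|^2)$ is
$$\sum_{c\notin\alpha}\big(|T|+2-\partial_cT\big)-2(q-3)=\sum_{v\in T}\big(|L_v|-\deg(v)\big)\ge|T|.$$
Therefore $\|\mathcal Lf\|_2^2\ge\frac12\langle f,\mathcal Lf\rangle$.

**Step 2: the kernel of $\mathcal L$ consists of the constants.** If $\mathcal Lf=0$, then every $D_{\alpha,T}f$ vanishes. By induction along the order, $f$ is unchanged by every flip of a free tree. It remains to show that these flips connect all colorings.

Fix a vertex $v$ of color $a$ and a target color $c\in L_v\setminus\{a\}$. First recolor each $c$-colored neighbor of $v$ that has another available color. These neighbors are pairwise nonadjacent, and each move flips a free singleton.

A remaining $c$-colored neighbor $u$ sees every color of $L_u\setminus\{c\}$ on its neighbors. Since $|L_u|-1\ge\deg(u)$, it sees each of these colors exactly once and sees no others. So $a\in L_u$, and $v$ is the only neighbor of $u$ with color $a$. The $\{a,c\}$-component of $v$ is therefore a free star, and flipping it gives $v$ the color $c$.

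Now fix the color of $v$ and use induction on $|V|$. A free tree of the smaller instance is also a free tree of the original one.

**Step 3: conclusion.** Steps 1 and 2 give $\mathrm{Var}\,f\le2\langle f,\mathcal Lf\rangle$. Take $f=\sum_v\varphi_v(\sigma_v)$. For a free $\alpha$-tree $T$,
$$|D_{\alpha,T}f|\le\frac12\sum_{v\in T}\mathrm{osc}\,\varphi_v.$$
By Cauchy–Schwarz,
$$\mathrm{Var}\,f\le\frac12\sum_\alpha\mathbb E\sum_{v:\,\sigma_v\in\alpha}(\mathrm{osc}\,\varphi_v)^2=\frac{q-1}2\sum_v(\mathrm{osc}\,\varphi_v)^2 .\qquad∎$$

## 5 Entropy contraction: proof of Lemma 8

*Proof of Lemma 8.* For $R\subseteq V$, let $h(R)=\mathrm{KL}(\nu_R\|\mu_R)$. We claim that
$$\sum_{\substack{u,v\notin R\\ u\ne v}}\big[h(R+u+v)-h(R+u)-h(R+v)+h(R)\big]\ge-K\sum_{v\notin R}\big[h(R+v)-h(R)\big], \tag{3}$$
where the sum on the left is over ordered pairs.

By the chain rule, both sides are averages over $\sigma_R\sim\nu_R$ of the same expressions for the conditioned instance. So it suffices to treat $R=\emptyset$.

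Let $\varphi_v=\nu_v/\mu_v$, so that $\mathbb E_\mu\varphi_v=1$. Apply the variational formula for relative entropy to the function $\log(\varphi_u\varphi_v)$. This gives
$$h(\{u,v\})\ge h(\{u\})+h(\{v\})-\log\mathbb E_\mu[\varphi_u\varphi_v]\ge h(\{u\})+h(\{v\})-\mathrm{Cov}_\mu(\varphi_u,\varphi_v).$$
Hence the left side of (3) is at least $-\mathrm{Var}_\mu(\sum_v\varphi_v)$. The lower bound on marginals and Pinsker's inequality give
$$(\mathrm{osc}\,\varphi_v)^2\le4q^{2q}\|\nu_v-\mu_v\|^2\le2q^{2q}h(\{v\}).$$
Lemma 7 now yields (3).

Let $\Phi(s)=\mathbb E\,h(R)$, where $R$ contains each vertex independently with probability $s$. The expectations of the left and right sums in (3) are $(1-s)^2\Phi''(s)$ and $(1-s)\Phi'(s)$. So
$$(1-s)\Phi''\ge-K\Phi'.$$
Equivalently, the nonnegative function $\psi(s)=\Phi'(s)(1-s)^{-K}$ is nondecreasing. It follows that
$$\Phi(1)-\Phi(1-\delta)\ge\psi(1-\delta)\frac{\gamma}{K+1},\qquad \Phi(1-\delta)\le\psi(1-\delta)\frac{1-\gamma}{K+1}.$$
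Therefore $\Phi(1-\delta)\le(1-\gamma)\Phi(1)$.

Recoloring a given set $S$ produces a distribution of relative entropy $h(V\setminus S)$. By convexity, $\mathrm{KL}(\nu P\|\mu)\le\Phi(1-\delta)$. Since $\Phi(1)=\mathrm{KL}(\nu\|\mu)$, the lemma follows. ∎

## 6 From entropy to marginals: proof of Lemma 9

*Proof of Lemma 9.* Let $x_i=\|\nu_{A_i}-\mu_{A_i}\|$. Choose an event $E_i$ depending only on $A_i$ with $\nu(E_i)-\mu(E_i)=x_i$. Set
$$f=\sum_ix_i\mathbf 1_{E_i},\qquad c_v=\sum_{i:\,v\in A_i}x_i .$$
Then $\nu f-\mu f=\|x\|_2^2$ and $\|c\|_2\le M\|x\|_2$.

Let $\rho$ be any distribution on colorings. Condition on $S$ and on the colors outside $S$, and let $\kappa$ be the relative entropy between the resulting conditional laws of $\rho$ and $\mu$.

Under $\mu$ the components $C$ of $S$ are independent, and recoloring $C$ changes $f$ by at most $\sum_{v\in C}c_v$. The bounded-differences estimate for the moment generating function, together with the variational formula, shows that the two conditional means of $f$ differ by at most
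$$\Big(\frac\kappa2\sum_C\Big(\sum_{v\in C}c_v\Big)^2\Big)^{1/2}\le\Big(\kappa\sum_vc_v^2\,|C_v|\Big)^{1/2}.$$

Average over $S$ and over the outside colors drawn from $\rho$. The chain rule gives $\mathbb E\kappa\le\mathrm{KL}(\rho\|\mu)$. By Cauchy–Schwarz and (1),
$$|\rho f-\rho Pf|\le M\|x\|_2\,\mathrm{KL}(\rho\|\mu)^{1/2}.$$

Take $\rho=\nu P^t$ and sum over $t\ge0$. By Lemma 8, $\nu P^t\to\mu$ and
$$\|x\|_2^2\le M\|x\|_2\,\mathrm{KL}(\nu\|\mu)^{1/2}\sum_{t\ge0}(1-\gamma)^{t/2}\le\frac{2M}\gamma\|x\|_2\,\mathrm{KL}(\nu\|\mu)^{1/2}.\qquad∎$$

## 7 Proof of Theorem 2

We first bound the speed at which the dynamics carries information. Let $S_1,\dots,S_t$ be the sets chosen in $t\ge1$ steps.

A *chain* is a concatenation of self-avoiding paths $Q_t,Q_{t-1},\dots,Q_1$, possibly of length zero, such that every vertex of $Q_s$ except its last lies in $S_s$. The expected number of chains of total length $j$ that start at a given vertex is at most
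$$\binom{j+t-1}{t-1}(q\delta)^j\le2^{t-1}4^{-j}.$$
The same bound holds for chains that end at a given vertex. In either case,
$$\mathbb E\,\#\{\text{such chains of length at least }k\}\le2^t4^{-k}. \tag{4}$$

*Proof of Theorem 2.* At most $q^{r+1}|D|$ vertices lie within distance $r+2$ of $D$ up to a further factor of $q$. Enlarging $C$, we may therefore assume $\ell\ge r+2$. Put $t=\ell-r-1$.

Let $N$ be the set of vertices outside $\Lambda$ with a neighbor in $D$, so that $|N|\le q|D|$. Let $W=V\setminus(\Lambda\cup N)$. Give each $w\in W$ the list of colors that $\eta$ does not use on its neighbors. These lists are the same for $\eta'$, and they define an instance on $G[W]$. Let $\mu$ be its uniform distribution.

Every list coloring of $W$ has between $1$ and $q^{|N|}$ extensions to $N$ that are compatible with $\eta$. Hence $\nu:=\mu^\eta_W$ satisfies
$$\mathrm{KL}(\nu\|\mu)\le|N|\log q. \tag{5}$$

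Run the dynamics $(X_s)$ for $\mu^\eta$ on $W\cup N$, started from stationarity. Run the dynamics $(Y_s)$ for $\mu$ on $W$, started from $X_0|_W$ and using the sets $S_s\cap W$. Couple them as follows. If a component of $S_s\cap W$ has no neighbor in $N$, and the two runs agree on its neighbors, recolor it identically in both.

By induction on $s$, if $X_t(x)\ne Y_t(x)$ then some chain runs from $x$ to $N$. By (4), the expected number of such vertices $x$ at distance at least $t$ from $N$ is at most $|N|2^{-t}$.

For $v$ with $\mathrm{dist}(v,D)\ge\ell$, let $A_v=B_r(v)\cap W$. These sets form a $q^r$-bounded family and lie at distance at least $t$ from $N$. Since $X_t|_W\sim\nu$ and $Y_t\sim\nu P^t$,
$$\sum_v\|\nu_{A_v}-(\nu P^t)_{A_v}\|^2\le\sum_v\Pr[X_t\ne Y_t\text{ on }A_v]\le q^r|N|2^{-t}.$$
By Theorem 6 and (5),
$$\sum_v\|(\nu P^t)_{A_v}-\mu_{A_v}\|^2\le4q^{2r}\gamma^{-2}(1-\gamma)^t|N|\log q .$$

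The same two bounds hold for $\eta'$, with the same $\mu$. The rest of $B_r(v)$ lies in $\Lambda\setminus D$, where $\eta$ and $\eta'$ agree. The triangle inequality in $\ell^2$ gives the theorem with $e^{-\lambda}=1-\gamma$. ∎

## 8 Proof of Theorem 4

On the infinite graph $G$, all components of $S$ are finite almost surely, by (1). So $P$ is well defined on $G$, and it preserves every Gibbs measure.

The dynamics is also local. Suppose two colored graphs have isomorphic $R$-balls around their roots, and couple the two runs as in Section 7. By (4), after $t$ steps they agree on the $r$-balls except with probability at most $q^r2^t4^{-(R-r)}$. For fixed $t$ and $r$ this tends to $0$ as $R\to\infty$.

As a starting point we use the *random greedy coloring*. Give the vertices i.i.d. uniform labels. Each vertex takes the least color not used by a neighbor with a smaller label. A decreasing path of length $k$ starts at a given vertex with probability at most $q^k/k!$. So this coloring is well defined on $G$, is a factor of i.i.d., and is local in the same sense.

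Fix a sofic approximation $(G_n)$. Let $\nu_t$ and $\nu_t^n$ be the laws, on $G$ and on $G_n$, after $t$ steps from the random greedy coloring. We have two facts.

- For fixed $t$ and $r$, the marginals of $\nu^n_t$ on the $r$-balls around $R$-good vertices tend to $(\nu_t)_{B_r(o)}$ as $R\to\infty$, uniformly in $n$.
- By Theorem 6,
$$\mathrm{KL}(\nu^n_t\|\mu_n)\le(1-\gamma)^t\,|V(G_n)|\log q. \tag{6}$$

### 8.1 An equivariant step that changes few colors

Running the dynamics forever does not produce a limiting coloring, because each step changes a fixed fraction of the colors. We will realize the step from $\nu_t$ to $\nu_{t+1}$ so that it changes only an exponentially small fraction.

Let $X\sim\nu_t$. Independently, take $S$ and i.i.d. uniform labels $U=(U_v)$. The *rank* of a component $C$ of $S$ is $\min_{v\in C}U_v$. Let $Y_C$ consist of $S$, $U$, and the colors of $X$ outside $S$ and on all components of smaller rank. Define two distributions on colorings of $C$:

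- $p_C$ is the conditional law of $X_C$ given $Y_C$;
- $u_C$ is uniform on the colorings of $C$ that are compatible with $X$ on the neighbors of $C$.

**Lemma 11.** *We have $\varepsilon_t:=\mathbb E\big[\mathbf 1_{o\in S}\,\|p_{C_o}-u_{C_o}\|\big]\le\big((1-\gamma)^t\log q\big)^{1/2}$.*

*Proof.* Make the same definitions on $G_n$, with $X\sim\nu^n_t$, and write $m=|V(G_n)|$. Under $\mu_n$, given $S$ and the colors outside $S$, the components are independent with laws $u_C$. Reveal them in order of rank. The chain rule gives
$$\mathbb E\sum_C\mathrm{KL}(p_C\|u_C)\le\mathrm{KL}(\nu^n_t\|\mu_n).$$
Also $\mathbb E\sum_C|C|^2\le m$, by (1). Cauchy–Schwarz, Pinsker's inequality and (6) give
$$\frac1m\sum_v\mathbb E\big[\mathbf 1_{v\in S}\|p_{C_v}-u_{C_v}\|\big]=\frac1m\,\mathbb E\sum_C|C|\,\|p_C-u_C\|\le\big((1-\gamma)^t\log q\big)^{1/2}. \tag{7}$$

We now transfer this bound to $G$. By the dual description of total variation, $\varepsilon_t$ is the supremum of
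$$\mathbb E\Big[\mathbf 1_{o\in S}\Big(\phi(X_{C_o},Y_{C_o})-\sum_\tau u_{C_o}(\tau)\,\phi(\tau,Y_{C_o})\Big)\Big] \tag{8}$$
over measurable functions $\phi$ with values in $[0,1]$.

By approximation in $L^1$, it suffices to consider functions $\phi$ that are local in the following sense: for some $r$, $\phi$ depends only on the restriction of $Y_{C_o}$ to $B_r(o)$, and it vanishes unless $C_o$ and its neighbors lie in $B_r(o)$.

Fix such a $\phi$. Outside an event whose probability tends to $0$ as $R\to\infty$, every component of $S$ that meets $B_r(o)$ lies in $B_{R-1}(o)$. Their ranks are then determined inside $B_R(o)$. By locality, the analogue of (8) at an $R$-good vertex $v$ of $G_n$ tends to (8) as $R\to\infty$, uniformly in $v$ and $n$.

That analogue is at most $\mathbb E[\mathbf 1_{v\in S}\|p_{C_v}-u_{C_v}\|]$. Average over $v$, let $n\to\infty$, and then let $R\to\infty$. This bounds (8) by the right side of (7). ∎

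We can choose the laws $p_C$ equivariantly. Fix one measurable version of the conditional law at the root, and translate it to the vertex of least label in each component.

Define a new coloring $X'$ as follows. Outside $S$, let $X'=X$. On each component $C$, use fresh randomness attached to its vertex of least label:

- with probability $\min\{1,u_C(X_C)/p_C(X_C)\}$, keep $X'_C=X_C$;
- otherwise, sample $X'_C$ from the normalization of $(u_C-p_C)_+$.

This is the maximal coupling of $p_C$ and $u_C$. Hence
$$\Pr[X'(o)\ne X(o)]\le\varepsilon_t. \tag{9}$$

We claim that $X'\sim\nu_{t+1}$. Condition on $Y_C$ and on the fresh randomness of all components of smaller rank. This determines $X'$ on those components. The conditional law of $X_C$ is still $p_C$, so the conditional law of $X'_C$ is $u_C$.

Apply this to finitely many components in order of rank. Given $S$, $U$ and $X$ outside $S$, their new colorings are independent with laws $u_C$. This is exactly one step of $P$, which proves the claim.

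### 8.2 Conclusion

*Proof of Theorem 4.* **(a)** Let $X_0$ be the random greedy coloring. Obtain $X_{t+1}$ from $X_t$ by the construction above, with new i.i.d. labels at each step. Each $X_t$ is an equivariant measurable function of i.i.d. labels and has law $\nu_t$.

By (9), Lemma 11 and the Borel–Cantelli lemma, each vertex changes color only finitely often. The limit is a proper coloring and a factor of i.i.d. Call its law $\mu_G$. Then $\nu_t\to\mu_G$ on every finite set. The definition of $\nu_t$ does not involve $(G_n)$, so neither does $\mu_G$.

**(b)** For an $r$-good vertex $v$, bound $\|(\mu_n)_{B_r(v)}-(\mu_G)_{B_r(o)}\|$ by passing through $\nu^n_t$ and $\nu_t$. This gives three terms.

- By Theorem 6, the first has average at most $2q^r\gamma^{-1}((1-\gamma)^t\log q)^{1/2}+o(1)$.
- By locality, the average of the second tends to $0$ as $n\to\infty$.
- The third tends to $0$ as $t\to\infty$.

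Letting $n\to\infty$ and then $t\to\infty$ proves (b).

The Gibbs condition for a finite set is a family of linear identities among marginals on balls. The measures $\mu_n$ satisfy them around good vertices. So (b) also shows that $\mu_G$ is a Gibbs measure.

**(c)** Let $\nu$ be an invariant Gibbs measure that is sofic, witnessed by $(G_n,\sigma_n)$. Let $E$ be an event on $B_r(o)$, and let $E_v$ be its copy at an $r$-good vertex $v$. Since $\nu P=\nu$ and the dynamics is local, for every $t$ we have
$$\nu(E)=\nu P^t(E)=\lim_{n\to\infty}\ \operatorname*{avg}_v\,P^t(\sigma_n,E_v).$$

Apply Theorem 6 to the point mass at $\sigma_n$. This gives
$$\limsup_{n\to\infty}\ \operatorname*{avg}_v\big|P^t(\sigma_n,E_v)-\mu_n(E_v)\big|\le2q^r\gamma^{-1}\big((1-\gamma)^t\log q\big)^{1/2}.$$
By (b), the average of $\mu_n(E_v)$ tends to $\mu_G(E)$. Letting $t\to\infty$ gives $\nu(E)=\mu_G(E)$. ∎

*Proof of Corollary 5.* We use the following theorem of Elek and Lippner [9]. A free probability-preserving action with a treeable orbit relation is sofic. That is, its labelled orbit graph, decorated by any finite measurable partition, is a local limit of finite labelled and decorated graphs. In particular, $\Gamma$ is a sofic group, so Theorem 4 applies.

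Let $\nu$ be an invariant Gibbs measure. Its product with a Bernoulli shift is a free action. Apply the theorem to this action, partitioned by the color at $o$. After deleting a vanishing fraction of the edges, the finite graphs have maximum degree at most $\Delta$ and are properly colored. So $\nu$ is sofic, and $\nu=\mu_G$ by Theorem 4(c).

Finally, let $\nu$ be a Gibbs measure that is invariant under a subgroup $\Gamma'$ of finite index. The average of its finitely many translates is an invariant Gibbs measure, so it equals $\mu_G$. Hence $\nu$ has a $\Gamma'$-invariant density with respect to $\mu_G$. A factor of i.i.d. is mixing, and so it is ergodic under the infinite subgroup $\Gamma'$. The density is therefore constant, and $\nu=\mu_G$. ∎
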